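\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathbf g}
\newcommand{\Q}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\mm}{\mathfrak m}
\newcommand{\kk}{\mathbf k}
\newcommand{\pr}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\ep}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\Pb}{\underline P}

\title[Equivariant Einstein-wave maps with general target]{Mass gap and geodesic
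completeness for 2+1 dimensional equivariant Einstein-wave maps with general target}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the 2+1 dimensional Einstein-wave map system with a circle symmetry,
allowing angular momentum, a potential and a cosmological constant. The target may be
any compact manifold, or any manifold of bounded geometry, with any isometric circle
action. We show that an untrapped disc of mass less than one can develop a singularity
only by bubbling off a harmonic sphere of area less than $2\pi/\kappa$, where $\kappa$
is the coupling constant. The bound on the mass is sharp. For asymptotically flat data,
without potential or cosmological constant, bubbling in finite time is the only
obstruction to causal geodesic completeness, whether or not the solution disperses. All
such data have geodesically complete developments if the sectional curvature of the
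target is at most $2\kappa$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we determine how an equivariant solution of the 2+1 dimensional
Einstein-wave map system can break down. Andersson, Gudapati and Szeftel \cite{AGS}
proved global regularity for asymptotically flat co-rotational solutions whose target is
a surface satisfying the Grillakis condition. We treat targets of any dimension, with
curvature of either sign, and show that harmonic spheres are the only source of
singularities. This result is local and needs no asymptotic condition. We then show that
an asymptotically flat solution without such a singularity is causally geodesically
complete, even if a large part of its mass stays near the axis forever.

We first recall what is known without gravity.

\subsection{Critical wave maps on Minkowski space}

Large data regularity for symmetric wave maps on $\R^{2+1}$ was obtained, under convexity
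conditions on the target, by Shatah and Tahvildar-Zadeh \cite{STZ} and by Christodoulou
and Tahvildar-Zadeh \cite{CTZ}. Struwe showed that a singular co-rotational map bubbles
off a harmonic sphere \cite{Str1}, and that radial maps into compact targets are regular
\cite{Str2}. Sterbenz and Tataru \cite{ST} proved the bubbling theorem without symmetry.

\subsection{The equivariant Einstein-wave map system}

Let $(N,h)$ be a complete connected Riemannian manifold with an isometric action of
$\mathbb S^1=\R/2\pi\mathbb Z$, generated by a Killing field $X$. The action may be
trivial, and its fixed points need not be isolated. Let $V\ge0$ be a smooth invariant
function on $N$, and let $\kappa>0$ and $\Lambda\le0$. A positive cosmological constant
can be included in $V$. For a 2+1 dimensional spacetime $(M,\g)$ and a map
$\Phi:M\to N$, the field equations are
\begin{equation}\label{EWM}
\mathrm{Ric}_\g=\kappa\,\Phi^*h+2(\Lambda+\kappa V(\Phi))\,\g,\qquad
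\mathrm{tr}_\g\nabla d\Phi=\nabla V(\Phi).
\end{equation}
The system of \cite{AGS} is the case $\Lambda=V=0$.

\begin{definition}[Equivariant data]
An equivariant data set is a smooth solution of the constraint equations for \eqref{EWM}
on $\Sigma=\R^2$ whose metric and second fundamental form are invariant under rotations,
and whose data for $\Phi$ intertwine rotations with the action on $N$.
\end{definition}

The maximal Cauchy development $(M,\g,\Phi)$ of \cite{CBG} inherits a Killing field
$\xi$ with $d\Phi(\xi)=X$. We do not assume that $\xi$ is hypersurface orthogonal. Its
zero set is a timelike geodesic $\Gamma$, the axis. Some control of the target at
infinity is needed.

\begin{definition}[Tame targets]\label{def:tame}
The target is tame if one of the following holds.
\begin{itemize}
\item[(A)] For each $y_0\in N$ and $c>0$, the points that can be joined to $y_0$ by a
curve with $\int|X|\,ds\le c$ form a relatively compact set.
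\item[(B)] The injectivity radius is bounded below, and the curvature tensor and $V$ are
bounded, as is each of their covariant derivatives.
\end{itemize}
A \emph{harmonic sphere} is a smooth nonconstant equivariant harmonic map
$\mathbb S^2\to N$. If (A) fails, we also allow it to take values in a smooth pointed
limit of $(N,h,X,y_i)$, for some sequence $y_i\in N$.
\end{definition}

Compact targets satisfy (A). For a surface $h=d\rho^2+g^2(\rho)d\theta^2$ with $g>0$ on
$(0,\infty)$ and $X=k\pr_\theta\neq0$, (A) is the condition $\int_0^\infty g=\infty$ of
\cite{AGS}. When $V=0$, homogeneous targets satisfy (B), and their pointed limits are
isometric to $N$.

\subsection{Mass and asymptotic flatness}

Let $r=|\xi|$. The mass of an orbit is
$$m=1-\g(\nabla r,\nabla r)-\Lambda r^2 .$$
Let $\nu$ be the future unit normal of $\Sigma$, and $e_1$ the outward unit normal of the
orbits in $\Sigma$. An orbit is \emph{untrapped} if $e_1(r)>|\nu(r)|$. When $\Lambda=V=0$,
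we call the data \emph{asymptotically flat} if, at the end of $\Sigma$,
\begin{equation}\label{AF}
r\to\infty,\qquad m\to m_\infty<1,\qquad \nu(r)=O(1),\qquad r|d\Phi|\to0 .
\end{equation}
Here $|d\Phi|$ includes the derivative along $\nu$. The data of \cite{AGS} have
$\nu(r)=0$, and satisfy the last condition by the Hamiltonian constraint. The energy of
the data is
$$E=\frac{2\pi}{\kappa}\big(1-\sqrt{1-m_\infty}\big)<\frac{2\pi}\kappa .$$

\subsection{The global existence conjecture and earlier results}

The 3+1 vacuum equations with a translational Killing field reduce to \eqref{EWM} with
$N=\mathbb H^2$ and $\Lambda=V=0$ \cite{Mon}. It is conjectured that all asymptotically
flat solutions of this problem are regular and complete, see \cite{AGS}. Rotationally
invariant maps were treated in \cite{BCM}. The theorem of \cite{AGS}, which builds on
\cite{G1}, concerns hypersurface orthogonal $\xi$ and maps $\Phi=(\phi,\theta)$ into
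surfaces with $\int_0^\infty g=\infty$ and $\rho g'+g>0$. Convergence of a concentrating
solution to a harmonic map was predicted in \cite{G1}. Small data scattering is studied
in \cite{DG,G2}, and a related Einstein-Klein-Gordon system in \cite{CZ}.

For $\Lambda<0$, Cicortas \cite{Cic} recently proved a mass gap for the circularly
symmetric massless scalar field, that is, for $N=\R$, $X=0$ and $V=0$: no singularity
forms in the domain of dependence of a disc of mass less than one. Rotating scalar fields
were studied numerically in \cite{JG}.

\subsection{Main results}

\begin{theorem}[Mass gap up to bubbling]\label{thm:gap}
Consider equivariant data for \eqref{EWM} with a tame target. Let $B\subset\Sigma$ be a
closed invariant disc whose boundary is untrapped and has mass $m_B<1$. Then one of the
following holds.
\begin{enumerate}
\item The future domain of dependence $D^+(B)\subset M$ is compact. In other words, the
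solution is smooth up to and including its tip.
\item The axis ends, after finite proper time, at a singularity where a positive amount
of mass concentrates. A harmonic sphere of area at most
$\frac{2\pi}{\kappa}(1-\sqrt{1-m_B})$ bubbles off there.
\end{enumerate}
\end{theorem}

The sphere is a limit of rescaled restrictions of $\Phi$ to incoming null cones, see
Proposition \ref{prop:bubble}. For an asymptotically flat solution without future
singularities, the limit of $m$ along an outgoing null cone decreases with the cone. We
call its infimum the \emph{final mass}.

\begin{theorem}[Geodesic completeness]\label{thm:complete}
Let $\Lambda=V=0$, and consider asymptotically flat equivariant data of energy $E$ with a
tame target.
\begin{enumerate}
\item $(M,\g)$ is future causally geodesically complete if and only if it has no future
singularity as in Theorem \ref{thm:gap}(2).
\item In that case, either the final mass is zero, or a harmonic sphere of area at most
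$E$ bubbles off at timelike infinity.
\item If there is no harmonic sphere of area at most $E$, then all geodesics of $(M,\g)$
are complete, and the final mass is zero in both time directions.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}
\item Suppose that the target is tame with sectional curvature at most $2\kappa$, or is a
noncompact surface satisfying \textup{(A)}. Then the first alternative of Theorem
\ref{thm:gap} always holds, and the conclusions of Theorem \ref{thm:complete}(3) hold for
all asymptotically flat data.
\item Assume \textup{(A)} and $\Lambda=V=0$, and let $E_0\le2\pi/\kappa$. The conclusions
of Theorem \ref{thm:complete}(3) hold for all asymptotically flat data with $E<E_0$ if and
only if there is no harmonic sphere of area less than $E_0$.
\end{enumerate}
\end{corollary}

The first part contains the regularity and completeness statements of \cite{AGS}. It also
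extends the mass gap of \cite{Cic}, in the setting of smooth Cauchy data, to nonlinear
and rotating matter.

\begin{remark}
The condition $m_B<1$ is sharp. For $N=\R$, $X=0$ and $\Lambda=V=0$, the Friedmann
solution $\g=t^2(-dt^2+|dx|^2)$, $\Phi=\sqrt{2/\kappa}\log|t|$ has $m=|x|^2/t^2$. The disc
$\{t=-1,\ |x|\le1\}$ has mass one, and its domain of dependence ends at a singularity,
although there are no harmonic spheres.
\end{remark}

\begin{remark}
The conjecture without rotational symmetry remains open. We also do not claim that every
harmonic sphere of area less than $2\pi/\kappa$ occurs at a finite time singularity.
\end{remark}

The framework of the proof is that of \cite{AGS}, and the passage from decay of kinetic
energy to a harmonic sphere is Struwe's idea \cite{Str1}. We point out three features.
\begin{itemize}
\item Along a single incoming null ray, the field equations are ordinary differential
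equations up to errors controlled by the kinetic energy on that ray. We extract the
bubble from these equations, and never take a limit of spacetimes.
\item The virial current of the matter is also the force in the virial identity of a
geodesic. Decay of the time-averaged kinetic energy therefore prevents a fast geodesic
from staying near the axis. This gives completeness without decay of the curvature there.
\item For a general target the wave equation is quadratic in $d\Phi$. We estimate the
weighted outgoing derivative used in \cite{CTZ,AGS}, but by a blow-up argument in the
style of Simon \cite{Sim}. This also localizes the map to one chart of the target.
\end{itemize}

The paper is organized as follows. Section \ref{sec:null} contains the reduced equations
and the a priori bounds. Section \ref{sec:first} locates first singularities, and Section
\ref{sec:nonc} proves the decay of kinetic energy. In Section \ref{sec:gap} we state two
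small energy results and deduce Theorem \ref{thm:gap}. Theorem \ref{thm:complete} and
Corollary \ref{cor} are proved in Section \ref{sec:geo}. The small energy results are
proved in Sections \ref{sec:holder}--\ref{sec:ext}, which do not use Sections
\ref{sec:bubbling}--\ref{sec:geo}.

\section{Null coordinates and a priori bounds}\label{sec:null}

We treat two settings together. In the \emph{local setting}, we enlarge the disc $B$ of
Theorem \ref{thm:gap} slightly, keeping its boundary untrapped and of mass $m_1<1$. We
call the radius of the new boundary $r_1$, and work in the domain of dependence of the
larger open disc. In the \emph{asymptotically flat setting}, we put $m_1=m_\infty$ and
$r_1=\infty$.

\subsection{The reduced equations}

The flow of a complete invariant timelike vector field identifies $M$ equivariantly with
$\R\times\R^2$. By causality, $\xi$ is spacelike off $\Gamma$. Hence
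$$\g=\check\g+r^2(d\theta+A)^2,\qquad \xi=\pr_\theta,$$
where $\check\g$ is a Lorentzian metric and $A$ a one-form on $\Q=M/\mathbb S^1$. Writing
$\g$ in polar coordinates shows that $\check\g$ and $A$ extend smoothly to the double of
$\Q$ across $\Gamma$, and that $r$ extends as a smooth odd function. The double is
globally hyperbolic. So there are null coordinates, smooth up to $\Gamma$, in which
$$\check\g=-\Om^2du\,dv,\qquad \Gamma=\{u=v\}.$$
We put $\tau=(v+u)/2$ and $\vr=(v-u)/2\ge0$.

Let $D_u,D_v$ denote covariant differentiation along the horizontal lifts of
$\pr_u,\pr_v$. Define the angular momentum $J$ by $dA=\Om^2Jr^{-3}du\wedge dv$, and set
$$p=D_v\Phi,\quad q=D_u\Phi,\quad U=V+\frac\Lambda\kappa,\quad
\mathbf f=\frac{|X|^2}{r^2}+\frac{2J^2}{\kappa r^4},\quad W=r^2(\mathbf f+2U).$$
Note that $J=O(r^3)$ at $\Gamma$. By the Kaluza-Klein formulas for the Ricci tensor, the
Einstein equations read
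\begin{gather}
\pr_v(\Om^{-2}r_v)=-\kappa r\Om^{-2}|p|^2,\qquad
\pr_u(\Om^{-2}r_u)=-\kappa r\Om^{-2}|q|^2,\label{ray}\\
r_{uv}=\frac{\kappa\Om^2}{4r}W,\qquad
J_v=\kappa r\langle X,p\rangle,\qquad J_u=-\kappa r\langle X,q\rangle,\label{ruv}\\
2\pr_u\pr_v\log\Om=-\kappa\langle p,q\rangle-\frac{r_{uv}}r-\frac{\Om^2J^2}{r^4}
+\kappa\Om^2U.\label{Om}
\end{gather}
The equation for $\Phi$ is $D_u(rp)+D_v(rq)=\frac{\Om^2}{2r}(\nabla_XX-r^2\nabla V)$.
Since $D_up-D_vq=-\Om^2Jr^{-3}X$, it gives
\begin{equation}\label{wave}
\begin{aligned}
D_u(\sqrt r\,p)&=-\frac{r_v}{2\sqrt r}\,q
+\frac{\Om^2}{4r^{3/2}}\Big(\nabla_XX-\frac{2J}rX-r^2\nabla V\Big),\\
D_v(\sqrt r\,q)&=-\frac{r_u}{2\sqrt r}\,p
+\frac{\Om^2}{4r^{3/2}}\Big(\nabla_XX+\frac{2J}rX-r^2\nabla V\Big).
\end{aligned}
\end{equation}

\subsection{The mass}

Where $r_u<0<r_v$, define $n>0$ by $n^2=-4\Om^{-2}r_ur_v=1-m-\Lambda r^2$. Then
\eqref{ray} and \eqref{ruv} give
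\begin{equation}\label{mass}
m_v=\kappa r\Big(\frac{n^2|p|^2}{r_v}+r_v(\mathbf f+2V)\Big)\ge0,\qquad
m_u=\kappa r\Big(\frac{n^2|q|^2}{r_u}+r_u(\mathbf f+2V)\Big)\le0 .
\end{equation}
The signs $r_u<0<r_v$ hold near the outer end of the data. Move inwards along $\Sigma$,
and then to the future along an incoming ray $v=\mathrm{const}$. As long as the signs
persist, $m$ does not increase, so $n^2\ge1-m_1$ and neither $r_u$ nor $r_v$ can vanish.
Thus the signs hold on the whole future $\Q^+$ of the data. There $0\le m\le m_1$, since
$m=0$ on $\Gamma$.

We may therefore fix the coordinates by $v=-u=r$ on $\Sigma$. Then $\Q^+$ is a relatively
open subset of
$$\mathcal H=\{u\le v<r_1,\ u+v\ge0\},$$
and it contains the causal past in $\mathcal H$ of each of its points.

\begin{lemma}\label{lem:apriori}
On $\Q^+$ we have $r_v\sim-r_u\sim\Om\sim n\sim1$ and $r\sim\vr$. On a neighbourhood of
fixed width of the image of $\Phi$, the bounds in \textup{(B)} hold, and $X$ and
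$\nabla X$ are bounded.
\end{lemma}

\begin{proof}
The bounds on $m$ give $n\sim1$. On $\Sigma$ we have $r_v-r_u=1$ and
$-4r_ur_v=n^2/e_1(r)^2\gtrsim1$. By \eqref{ruv} and \eqref{mass},
\begin{equation}\label{logr}
|\pr_u\log r_v|\le n^{-2}|\pr_u(m-\Lambda r^2)|,\qquad
|\pr_v\log|r_u||\le n^{-2}\pr_v(m-\Lambda r^2).
\end{equation}
The function $m-\Lambda r^2$ is bounded and monotone in each variable. Integrating the
first inequality from $\Sigma$ gives $r_v\sim1$. Integrating the second from $\Sigma$, or
from $\Gamma$ where $r_u=-r_v$, gives $-r_u\sim1$. The bounds on $\Om$ and $r$ follow.

Each point is joined to $\Gamma$ by a past directed ray $u=\mathrm{const}$, followed if
necessary by a segment of $\Sigma$. By \eqref{mass} and the Cauchy-Schwarz inequality,
the image under $\Phi$ of a horizontal lift of this path satisfies $\int|X|\,ds\les1$.
Since $X=0$ on $\Phi(\Gamma)$, this settles case (A). In case (B), the Killing identity
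gives $|\nabla^2X|\les|X|$. Integration along the same curves bounds $\nabla X$, and then
$|X|^2$.
\end{proof}

\subsection{Transport estimates}

Let $\beta^2=|\Lambda|/\kappa+\|V\|_{C^2}$, the norm being taken on the neighbourhood of
Lemma \ref{lem:apriori}. Then $\beta r\les1$ in both settings. Put
$$\cA^2=r(|q|^2+\mathbf f+\beta^2),\qquad \cB^2=r(|p|^2+\mathbf f+\beta^2),\qquad
\mm=m+\beta^2r^2 .$$
By \eqref{mass},
\begin{equation}\label{flux}
\mm_v\sim\cB^2,\qquad -\mm_u\sim\cA^2 .
\end{equation}

\begin{lemma}
On $\Q^+$ we have
\begin{equation}\label{AB}
|\pr_u\cB|\les\cA/r,\qquad |\pr_v\cA|\les\cB/r,\qquad r\cB^2\les1,
\end{equation}
and, for $-v\le u_0\le u<v$,
\begin{equation}\label{key}
\cB^2(u,v)\les\cB^2(u_0,v)+\frac{u-u_0}{(v-u)(v-u_0)}\big(\mm(u_0,v)-\mm(u,v)\big).
\end{equation}
\end{lemma}

\begin{proof}
The function $\cB$ is the length of the vector
$(\sqrt r\,p,\ r^{-1/2}X,\ \sqrt{2/\kappa}\,r^{-3/2}J,\ \sqrt r\beta)$. By \eqref{ruv},
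\eqref{wave} and Lemma \ref{lem:apriori}, the $D_u$ derivative of each entry is
$O(\cA/r)$. The argument for $\cA$ is symmetric. Integrating in $u$ and using
Cauchy-Schwarz and \eqref{flux} gives \eqref{key}.

On $\Sigma$, $r\cB^2$ is bounded. In the asymptotically flat setting it tends to zero,
because \eqref{AF} and \eqref{ruv} give $J=o(r)$. The last bound in \eqref{AB} now follows
from \eqref{key} with $u_0=-v$.
\end{proof}

The equations and these bounds are unchanged if $u,v,r,J$ are divided by a constant
$\ell$ while $\Lambda,V,\beta^2$ are multiplied by $\ell^2$. We use this rescaling, and
translations in $\tau$, freely. We write
$$\Delta(u_0,v_0)=\{u_0\le u\le v\le v_0\}.$$
This triangle has its lower side on $u=u_0$ and its upper side on $v=v_0$. The function
$\mm$ is largest at the outer vertex $(u_0,v_0)$.

\section{First singularities lie on the axis}\label{sec:first}

A point of $\mathcal H\setminus\Q^+$ is a \emph{first singularity} if the rest of its
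causal past in $\mathcal H$ lies in $\Q^+$. Minimizing $\tau$ shows that the past of every
point of $\mathcal H\setminus\Q^+$ contains one.

\begin{lemma}\label{lem:first}
A first singularity has the form $O=(u_O,u_O)$, and then
$\mathcal H\cap\{u<u_O\}\subset\Q^+$.
\end{lemma}

\begin{proof}
Suppose that $O$ is off the axis, and consider a small characteristic rectangle with its
future vertex $O$ removed. There $r$ is bounded below, so $\cB$ and then $\cA$ are bounded
by \eqref{AB}. Choose $\theta$ so that $A=a\,dv$. The equations for $r_{uv}$,
$\pr_u\pr_v\log\Om$, $D_up$ and $J_u$, together with $a_u=\Om^2Jr^{-3}$, form a semilinear
hyperbolic system in two variables for $(r,\log\Om,\Phi|_{\theta=0},J,a)$. The unknowns
stay in a compact set, because $N$ is complete. The first derivatives of $r$ and $\Phi$
are bounded, and so are those of $\log\Om$, by \eqref{Om}. The continuation criterion for
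the characteristic initial value problem, used as in \cite{Daf} and
\cite[Section 3]{AGS}, extends the solution smoothly past $O$. This contradicts
maximality.

A point of $\mathcal H\setminus\Q^+$ with $u<u_O$ would have a first singularity in its
past. That singularity would lie on the axis below $O$, which is impossible.
\end{proof}

\section{Non-concentration of kinetic energy}\label{sec:nonc}

We consider two cases.
\begin{itemize}
\item[(I)] There is a first singularity, which we translate to $O=(0,0)$. We put
$m_*=\lim_{u\uparrow0}\mm(u,0)$ and $\Delta^\ell=\Delta(-4\ell,-\ell)$, and let
$\ell\to0$.
\item[(II)] We are in the asymptotically flat setting and $\Q^+=\mathcal H$. We let
$m_*=\lim_{u\to\infty}m(u,\infty)$ be the final mass, put
$\Delta^\ell=\Delta(\ell,4\ell)$, and let $\ell\to\infty$.
\end{itemize}

\subsection{Non-concentration away from the axis}

The next lemma is a version of the argument of \cite{CTZ,STZ}, which was adapted to
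gravity in \cite{G1,AGS}. For case (II) on Minkowski space, see \cite{CTZ2,CKLS}.

\begin{lemma}\label{lem:ext}
Let $0<\la<1$. In case \textup{(I)}, $\mm(u,\la u)\to m_*$ as $u\uparrow0$. In case
\textup{(II)}, $m(u,u/\la)\to m_*$ as $u\to\infty$, and
\begin{equation}\label{Bdecay}
\sup_{u\le\la v}r\cB^2(u,v)\to0\qquad\text{as }v\to\infty .
\end{equation}
If $m_*=0$, then \eqref{Bdecay} also holds for $\la=1$.
\end{lemma}

\begin{proof}
By monotonicity, the upper limit of the mass along the given line is at most $m_*$. Write
its lower limit as $m_*-d(\la)$. The function $d\ge0$ is bounded and nondecreasing.

In case (I), fix $u_0<0$. Integrate \eqref{key} over $v=\la'u$, $0<\la'<\la$, and use
\eqref{flux}:
$$\mm(u,0)-\mm(u,\la u)\les\int_{\la u}^0\cB^2(u_0,v)\,dv
+\int_0^\la\frac{\mm(u_0,0)-\mm(u,\la'u)}{1-\la'}\,d\la' .$$
In case (II), fix $u_0>0$ and integrate over $v=u/\la'$:
$$m(u,\infty)-m(u,u/\la)\les\int_{u/\la}^\infty\cB^2(u_0,v)\,dv
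+\int_0^\la\frac{m(u_0,\infty)-m(u,u/\la')}{(1-\la')^2}\,d\la' .$$
Pass to the limit in $u$, using Fatou's lemma, and then in $u_0$. In both cases we get
$d(\la)\les\int_0^\la d(\la')(1-\la')^{-2}d\la'$. Hence $d=0$ by Gronwall's lemma.

For \eqref{Bdecay}, integrate $|\pr_u\cB|\les\cA/r$ from $\Sigma$, and split the integral
at $\pm u_0$. The data and the middle piece contribute $o(1)$ to $r\cB^2$. By
Cauchy-Schwarz, the other two pieces contribute at most a constant times
$$m_\infty-m(-u_0,u_0)+m(u_0,\infty)-m(\la v,v).$$
Let $v\to\infty$ and then $u_0\to\infty$.
\end{proof}

\subsection{The virial identity}

Let $T=\frac n2(r_v^{-1}\pr_v-r_u^{-1}\pr_u)$, the future unit vector tangent to the level
sets of $r$. Define
$$\kk=|D_T\Phi|^2+\frac{2J^2}{\kappa r^4},\qquad
\eta_+=\frac{r^2|p|^2}{r_v}-\frac{r_vW}{n^2},\qquad
\eta_-=\frac{r^2|q|^2}{r_u}-\frac{r_uW}{n^2}.$$
The following identity corresponds to the multiplier $r\pr_r$ of \cite{AGS}. The angular
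momentum enters it with the same sign as the kinetic energy.

\begin{lemma}\label{lem:virial}
We have
\begin{equation}\label{virial}
\pr_u\eta_++\pr_v\eta_-=-r\Om^2(\kk-2U).
\end{equation}
In cases \textup{(I)} and \textup{(II)},
$\ell^{-1}\iint_{\Delta^\ell}r\kk\,du\,dv\to0$.
\end{lemma}

\begin{proof}
Put $z=2J^2/(\kappa r^4)-2U$. From \eqref{wave}, \eqref{ruv} and
$\nabla_XX=-\frac12\nabla|X|^2$ we obtain
$$\pr_u(r|p|^2)=-r_v\langle p,q\rangle-\frac{\Om^2}{4r}\big(W_v+2rr_vz\big).$$
Since $-r_u/n^2=\Om^2/(4r_v)$, equations \eqref{ray} and \eqref{ruv} then give
$$\pr_u\frac{r^2|p|^2}{r_v}-\pr_v\frac{r_uW}{n^2}
=\frac{r_u}{r_v}r|p|^2-r\langle p,q\rangle-\frac{r\Om^2}2z .$$
The same identity holds with $(u,q)$ and $(v,p)$ exchanged. The sum of the two is
\eqref{virial}, because $r_ur_v|p/r_v-q/r_u|^2=-\Om^2|D_T\Phi|^2$.

Rescale and translate $\Delta^\ell$ to $\Delta(0,1)$, and integrate \eqref{virial}. The
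rescaled $U$ tends to zero. We have $|\eta_+|\les r\mm_v$ and $|\eta_-|\les r|\mm_u|$, so
the boundary terms are bounded by $\int r|d\mm|$ over the two null sides. On each side
$\mm$ is bounded and monotone, and by Lemma \ref{lem:ext} it tends to $m_*$ away from the
axis. So these integrals tend to zero.
\end{proof}

\section{Proof of the mass gap theorem}\label{sec:gap}

\subsection{Two small energy results}

From now on $\delta=2/5$. The following results are proved in Sections
\ref{sec:holder}--\ref{sec:ext}.

\begin{proposition}\label{prop:holder}
There is $\ep_0>0$ with the following property. If $r\cB^2\le\ep^2\le\ep_0^2$ on a
triangle $\Delta(u_0,v_0)\subset\Q^+$, then on its part where $u\ge(u_0+v_0)/2$ we have
$$r\cB^2+\mm\les\ep^2\Big(\frac r{v_0-u_0}\Big)^{2\delta}.$$
\end{proposition}

\begin{theorem}[Regularity in the absence of concentration]\label{thm:small}
At a first singularity, $m_*>0$.
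\end{theorem}

\subsection{Bubbling along null rays}\label{sec:bubbling}

Parametrize an incoming ray by $s$, where $ds=dr/(rn)$, and let $\psi(s)$ be the value of
$\Phi$ along a horizontal lift. On the corresponding null cone, $\Phi$ is the map
$(s,\theta)\mapsto e^{i\theta}\cdot\psi(s)$.

\begin{proposition}\label{prop:bubble}
Suppose that $m_*>0$, in case \textup{(I)} or \textup{(II)}. Then a sequence of these
maps, taken along rays in $\Delta^\ell$ and translated in $s$, converges locally uniformly
on $\R\times\mathbb S^1$ to a harmonic sphere of area at most
$\frac{2\pi}\kappa(1-\sqrt{1-m_*})$.
\end{proposition}

\begin{proof}
\emph{Choice of the rays.} Rescale $\Delta^\ell$ to $\Delta(0,1)$. By Lemma
\ref{lem:virial} there are $v_\ell\in[\frac12,1]$ such that
$\int_0^{v_\ell}r\kk(u,v_\ell)\,du\to0$. Fix a small $\ep$ with $\ep^2<m_*$. Let $x_\ell$
be a point of the ray $v=v_\ell$ at which $\mm=\ep^2$, and put $s=0$ there. By Lemma
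\ref{lem:ext}, $r(x_\ell)\to0$, so the range of $s$ exhausts $\R$.

We have $\mm\le\ep^2$ on the triangle with outer vertex $x_\ell$. Shrink this triangle by
the factor $\ep^2$ towards its upper vertex. On the smaller triangle $r\cB^2\les\ep^2$, by
\eqref{AB} and \eqref{key}. Proposition \ref{prop:holder} therefore gives $s_1<0$,
independent of $\ell$, such that along the ray
\begin{equation}\label{nontriv}
\mm(s_1)\le\ep^2/2,\qquad \mm(0)=\ep^2 .
\end{equation}

\emph{The limit.} Let a prime denote covariant differentiation in $s$. Then
$\psi'=rnq/r_u$. Put $Y=rnp/r_v$, $Z=Y-\psi'=2rD_T\Phi$ and $j=J/r$. Equations
\eqref{ray} and \eqref{ruv} give
$$n'=-\frac\kappa2(W+|\psi'|^2),\qquad(\log r_v)'=-\frac{\kappa W}n,\qquad
W=|X|^2+\frac2\kappa j^2+2r^2U .$$
With these, the first equation in \eqref{wave} becomes
$$Y'=-\nabla_XX+2jX+r^2\nabla V+\frac n2Z+\frac\kappa{2n}\big(W-|\psi'|^2\big)Y .$$
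Here $Y$ and $j$ are bounded by \eqref{AB}. The terms $r^2U$ and $r^2\nabla V$ tend to
zero uniformly. By the choice of the rays, $\int(|Z|^2+j^2)\,ds\to0$.

In case (A) the curves lie in a fixed compact set. In case (B), a subsequence of the
pointed manifolds $(N,h,\psi(0))$ converges smoothly to a complete manifold of bounded
geometry \cite{Pet}. The Killing fields converge along a further subsequence, since $X$
and $\nabla X$ are bounded at the base points. In either case, the Arzel\`a-Ascoli
theorem yields a locally uniform limit $(\psi,Y,n)$ on $\R$, with $Y=\psi'$ and
$$Y'=-\nabla_XX-\frac\kappa{2n}HY,\qquad n'=-\frac\kappa2(|X|^2+|Y|^2),\qquad
H:=|Y|^2-|X|^2 .$$
Moreover $\sqrt{1-m_*}\le n\le1$, so $|X|^2+|Y|^2$ is integrable. By \eqref{nontriv}, $n$
is not constant.

We compute $H'=-\kappa n^{-1}|Y|^2H$. Since $|Y|^2$ is integrable, $H$ either vanishes
identically or is bounded away from zero. Since $H$ is integrable, it vanishes. Thus
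$\Psi(s,\theta)=e^{i\theta}\cdot\psi(s)$ is a nonconstant weakly conformal harmonic map,
with area $\frac{2\pi}\kappa(n(-\infty)-n(+\infty))$.

\emph{The ends.} The function $f=|X(\psi)|^2$ is integrable and Lipschitz, so it tends to
zero as $|s|\to\infty$. Wirtinger's inequality, applied in a normal chart to the short
orbit of $\psi(s)$, gives $|\nabla_XX|\ge(1-o(1))|X|$. The Killing identity then gives
$$\tfrac12f''\ge|\nabla_XX|^2-Cf^2\ge\tfrac12f\qquad\text{for large }|s| .$$
Hence $|\psi'|^2=f$ decays exponentially, and $\Psi$ extends continuously to
$\mathbb S^2$. The extension is smooth by the removable singularity theorem for harmonic
maps of finite energy \cite{SU}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gap}}

Let $r_B$ be the radius of $\pr B$. If $\mathcal H\cap\{v\le r_B\}\subset\Q^+$, then
$D^+(B)$ is compact. Otherwise Lemma \ref{lem:first} gives a first singularity on the axis
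with $v\le r_B$. It is reached in finite proper time because $\Om\sim1$. By Theorem
\ref{thm:small} and \eqref{mass}, $0<m_*\le m_B$. Proposition \ref{prop:bubble} concludes
the proof.\qed

\section{Geodesic completeness}\label{sec:geo}

In this section we are in case (II), so $U=\beta=0$ and $n^2=1-m$.

\subsection{The geodesic equations}

Let $\gamma(s)$ be an affinely parametrized geodesic with
$\mu=-\g(\dot\gamma,\dot\gamma)\in\{0,\pm1\}$. The quantity $L=\g(\dot\gamma,\xi)$ is
constant, and the projection $x$ of $\gamma$ to $\Q$ satisfies
$$\check\nabla_{\dot x}\dot x_a=L\,(dA)_{ab}\,\dot x^b+L^2r^{-3}\pr_ar .$$
Let $P=\Om^2\dot u/(2r_v)$ and $\Pb=r_v\dot v$, so that $2P\Pb=\mu+L^2/r^2$. Contracting
with $r_v^{-1}\pr_v$ and $2r_v\Om^{-2}\pr_u$, and using \eqref{ray}, we find
\begin{equation}\label{geo}
\dot P=\Xi P-\frac{L^2}{r^3},\qquad \dot\Pb=-\Xi\Pb+\frac{n^2L^2}{2r^3},\qquad
\Xi=\frac{\kappa r|p|^2}{r_v}\dot v-\frac{r_{uv}}{r_v}\dot u+\frac{2LJ}{r^3}.
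\end{equation}
Put $|\dot\gamma|^2=\dot u^2+\dot v^2+L^2/r^2$. Since $r\cB^2\les1$, we have
\begin{equation}\label{Xi}
|\Xi|\les r^{-1/2}\cB\,|\dot\gamma| .
\end{equation}
A geodesic other than $\Gamma$ meets $\Gamma$ only if $L=0$, and then at isolated times.

\subsection{Causal geodesics}

\begin{proposition}\label{prop:causal}
In case \textup{(II)}, for any value of $m_*$, every causal geodesic is future complete.
\end{proposition}

\begin{proof}
Along a future inextendible causal geodesic, $\tau\to\infty$. The axis and the null
geodesics with $L=0$ are complete because $\Om\sim1$. Suppose that some other causal
geodesic has finite affine length to the future. Put $w=(\mu+L^2/r^2)^{1/2}$, and define
the rapidity $\chi$ by $\Pb=\frac n2we^\chi$, $P=\frac1nwe^{-\chi}$. Then
$$\dot r=nw\sinh\chi,\qquad \cE:=w\cosh\chi\sim\dot\tau\sim|\dot\gamma| .$$
From \eqref{geo} and \eqref{mass},
\begin{equation}\label{chi}
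\frac d{ds}(\chi+\log n)=\frac{n\cE}r\Big(1-\frac\mu{w^2}\Big)-\Xi,\qquad
r\Big(\Xi+\frac{\dot n}n\Big)=\frac{2LJ}{r^2}+\frac\kappa2(\eta_+\dot v-\eta_-\dot u).
\end{equation}

\emph{Step 1: $\limsup r/\tau>0$.} We have
$\chi\tanh\chi\ge\tanh^2\chi\ge\mu/w^2-\mu/\cE^2$ and $\mu/\cE\le1$. So \eqref{chi} gives
\begin{equation}\label{rchi}
\frac d{ds}(r\chi)\ge n(\cE-1)-\frac{2LJ}{r^2}-\frac\kappa2(\eta_+\dot v-\eta_-\dot u).
\end{equation}
The function $r\chi$ is continuous at crossings of the axis. Suppose that $r=o(\tau)$.
Then eventually $\gamma$ is a graph $u=u(v)\ge v/2$. Put
$\mathcal K(v)=\int_{v/2}^vr\kk\,du$. By Lemma \ref{lem:virial},
$\int_0^v\mathcal K=o(v)$.

Integrating \eqref{virial} from $\gamma$ to the axis along an incoming ray gives
$$\eta_+-\eta_-\frac{du}{dv}=\frac d{dv}\int_{u(v)}^v\eta_-\,du+O(\mathcal K(v)).$$
The integral on the right is $O(r)$. Hence the last term of \eqref{rchi} has integral
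$o(\tau)$. Next, \eqref{ruv} gives $|\pr_u(J^2/r^2)|\les r^{-3/2}|J|\cA$. Integrating from
the axis, we find $J^2/r^2\les\mathcal K^{1/2}$ on $\gamma$. Since
$|L|/r\les\sqrt{\dot u\dot v}$,
$$\int\frac{|LJ|}{r^2}\,ds\les\tau^{1/2}\Big(\int\mathcal K^{1/2}dv\Big)^{1/2}=o(\tau).$$
As $s$ is bounded, \eqref{rchi} yields $r\chi\gtrsim\tau$ for large $\tau$. Then
$\chi\to\infty$ and $dr/d\tau\sim\tanh\chi\gtrsim1$, which contradicts $r=o(\tau)$.

\emph{Step 2: $\liminf r/\tau>0$.} Otherwise, for some small $\ep_1>0$, there are
arbitrarily late times at which $r=\ep_1\tau$ and $dr/d\tau\ge\ep_1$. Put
$\chi_*=\chi+\log(n/\sqrt{1-m_*})$. At these times $\chi_*-\chi\to0$ by Lemma
\ref{lem:ext}, so $\chi_*\ge c_1$ for some $c_1\in(0,1)$.

Let $0<\ep<\ep_1$. In the region $r\ge\ep\tau$ we have $|\Xi|\le o(1)\cE/r$, by
\eqref{Bdecay} and \eqref{Xi}. There also $\chi\ge\chi_*-o(1)$, by Lemma \ref{lem:ext} and
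the monotonicity of $m$. When $0\le\chi_*\le1$ we have $\cE\sim w$, and \eqref{chi} gives
$\dot\chi_*\ge-C/r$. Start at a sufficiently late time as above. Since the affine length
is finite, $\chi_*\ge c_1/2$ for as long as $r\ge\ep\tau$. During this time
$dr/d\tau\ge c_2$, where $c_2>0$ does not depend on $\ep$. If $\ep<c_2$, the geodesic
never leaves the region, a contradiction.

\emph{Step 3.} By Step 2 and \eqref{Bdecay}, $|\Xi|\le o(1)\dot\tau/\tau$. The function
$\sigma=\Pb+P/2\sim\dot\tau$ satisfies $\dot\sigma\le|\Xi|\sigma$, by \eqref{geo} and
$n\le1$. Thus $\dot\tau\les\tau^{1/2}$ for large $\tau$, and the affine length is
infinite.
\end{proof}

\subsection{Spacelike geodesics}

\begin{proposition}\label{prop:space}
If case \textup{(II)} holds with $m_*=0$ in both time directions, then every geodesic is
complete.
\end{proposition}

\begin{proof}
By \eqref{Bdecay} with $\la=1$, and by Proposition \ref{prop:holder} on $\Delta(v/2,v)$,
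we have $\sqrt r\,\cB\le o(1)(r/v)^\delta$ uniformly on $\Q^+$ as $v\to\infty$.

Call an arc of $\gamma$ \emph{fast} if $|\dot\gamma|\ge c_0$ on it, where $c_0$ is a large
constant. Consider a fast arc in $\Q^+$, and put
$$\sigma=\Pb+\frac P2,\qquad y=\frac{\Pb-P/2}\sigma,\qquad G=\frac{L^2}{r^3\sigma},\qquad
\vartheta=1-\frac m2(1-y).$$
Then $\sigma^2(1-y^2)=\mu+L^2/r^2$. After reversing the parameter if necessary, we
therefore have $\sigma\sim\dot\tau\sim|\dot\gamma|$, $|y|\le1+O(c_0^{-2})$ and
$\vartheta\sim1$. By \eqref{geo},
\begin{equation}\label{sy}
\frac{\dot\sigma}\sigma=-\Xi y-\frac m2G,\qquad \dot y=\vartheta G-\Xi(1-y^2),\qquad
\dot r=\sigma(y+1-\vartheta).
\end{equation}
For $0<b\le\delta$ it follows that
$$\frac d{ds}(r^by)=r^{b-1}\sigma\Big(by(y+1-\vartheta)+\vartheta(1-y^2)+O(c_0^{-2})
+O(\sqrt r\,\cB)\Big).$$
The expression $y(y+1-\vartheta)$ equals $1$ at $y=1$ and $1-m$ at $y=-1$. So the bracket
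has a positive lower bound if $b$ is small and $c_0$ and $\tau$ are large.

On the part of the arc where $\ell\le\tau\le2\ell$, the values of $v$ are comparable to
one another, and $r\les v$. For large $\ell$ we obtain
$\int(r/v)^b\sigma r^{-1}ds\les1$ on this part. By \eqref{Xi}, $\int|\Xi|\,ds=o(1)$ there
as $\ell\to\infty$, uniformly over all fast arcs. On a fixed slab $0\le\tau\le\ell_0$ the
function $r^{-1/2}\cB$ is bounded, and so is $\int|\Xi|\,ds$.

By \eqref{sy}, $\int G\,ds\les1+\int|\Xi|\,ds$. Hence the oscillation of $\log\sigma$ on
the arc is at most $C+\frac14\log(2+\sup\tau)$. The same holds in the past of $\Sigma$,
and a fast arc crosses $\Sigma$ at most once. Therefore
$$|\dot\gamma(s)|\le C_\gamma\Big(2+\sup_{[0,s]}|\tau\circ\gamma|\Big)^{1/2}.$$
On a bounded parameter interval, $\tau$ and then $|\dot\gamma|$ are thus bounded. So
$\dot\gamma$ stays in a compact subset of $TM$, and $\gamma$ extends.
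\end{proof}

\subsection{Proofs of Theorem \ref{thm:complete} and Corollary \ref{cor}}

If there is a first singularity, the axis is an incomplete timelike geodesic. If there is
none, we are in case (II), and Proposition \ref{prop:causal} applies. This proves (1).
Part (2) is Proposition \ref{prop:bubble}, since $m_*\le m_\infty$. Part (3) follows from
Theorem \ref{thm:gap} and part (2), applied in both time directions, and Proposition
\ref{prop:space}.

We turn to the corollary. A harmonic sphere is a branched minimal immersion \cite{SU}. If
the sectional curvature is at most $2\kappa$, a bound which passes to pointed limits, then
the Gauss equation and the Gauss-Bonnet formula give $4\pi\le2\kappa\,\mathrm{Area}$. The
spheres in our theorems have smaller area. A harmonic sphere in a surface is an open map,
which forces the surface to be compact. This proves (1).

One implication in (2) is Theorem \ref{thm:complete}(3). For the other we use the static
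solutions of \cite{CG}. Let $\Psi$ be a harmonic sphere of area $E<2\pi/\kappa$, viewed as
a map on $\R^2$. Let $\zeta$ be a smooth radial solution of
$-\Delta\zeta=\frac\kappa2|\nabla\Psi|^2$. Since $\Psi$ is weakly conformal,
$\g=-dt^2+e^{2\zeta}|dx|^2$ and $\Phi=\Psi$ solve \eqref{EWM}. We have
$n=1+x\cdot\nabla\zeta\to1-\kappa E/2\pi>0$ and $r|d\Phi|=\sqrt2|X|\to0$. So this solution
is asymptotically flat with energy $E$, and its final mass is $m_\infty>0$.\qed

\section{A weighted bound for the outgoing derivative}\label{sec:holder}

\subsection{A linear estimate}

In normal coordinates centred at a point of $\Phi(\Gamma)$ the action is linear. Thus
$X(y)=Ky$, where $K$ is skew-symmetric and $e^{2\pi K}=I$. We may use the same $K$ at all
these points, since $\nabla X$ is parallel along curves on which $X=0$. For
$\R^{\dim N}$-valued functions $w$ on a triangle $\Delta$, put
\begin{gather*}
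\cL w=w_{uv}+\frac{w_u-w_v}{4\vr}-\frac{K^2w}{4\vr^2},\\
\|w\|_\Delta=\sup_\Delta\vr^{1-\delta}|w_v|
+\sup_{(u,v)\in\Delta}\vr^{-\delta}\Big(\int_u^v\vr|w_u|^2(u',v)\,du'\Big)^{1/2}.
\end{gather*}
The flat wave operator in the polar coordinates $(\tau,\vr,\theta)$ maps $e^{\theta K}w$
to $-4e^{\theta K}\cL w$. Integrating, with Cauchy-Schwarz on dyadic intervals of $\vr$,
we obtain
\begin{equation}\label{hold}
|w(u,v)-w(u,u)|+|w(u,v)-w(v,v)|\les\vr^\delta\|w\|_\Delta .
\end{equation}

\begin{lemma}\label{lem:linear}
For each $\alpha>0$ there are $R>2$ and $\alpha'>0$ with the following property. Let $w$
be smooth on $\Delta=\Delta(-R,0)$, with $Kw=0$ on the axis. If $\|w\|_\Delta\le1$ and
$\sup_v\int_{-R}^v\vr|\cL w|\,du\le\alpha'$, then $|w_v(-2,0)|\le\alpha$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $w_i$ with $R=i$ and $\alpha'=1/i$. Subtracting a
constant in $\ker K$, we arrange that $w_i(0,0)=0$. By \eqref{hold},
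$|w_i|\les|u|^\delta$. The $w_i$ are locally equicontinuous, by \eqref{hold} near the axis
and by the definition of the norm away from it. So a subsequence converges locally
uniformly on $\{u\le v\le0\}$. The limit $w$ solves $\cL w=0$ weakly in the interior.

We claim that $w=0$. Let $\varphi\in C_c^\infty(\{u<v<0\})$, and let $z$ solve
$\cL z=\pr_\tau\varphi$, where $e^{\theta K}z$ is the advanced solution of the flat wave
equation on $\R^{2+1}$. Then $z$ vanishes near $v=0$. In the far past, $e^{\theta K}z$ is
the time derivative of a free wave with smooth compactly supported data. The standard
decay estimate \cite[Section 6.2]{Hor} gives
$|z|\les\langle u\rangle^{-1/2}\langle v\rangle^{-3/2}$. For large fixed $S$, Green's
formula yields
$$\iint_{\Delta(-S,0)}\vr\,(w_i\cdot\pr_\tau\varphi-z\cdot\cL w_i)\,du\,dv
=\int_{-S}^0z\cdot\Big(\vr\,\pr_vw_i+\frac{w_i}4\Big)(-S,v)\,dv=O(S^{\delta-1/2}).$$
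Letting $i\to\infty$ and then $S\to\infty$, we find $\pr_\tau w=0$. So $w$ is a function
of $\vr$ that solves $(\vr\pr_\vr)^2w=-K^2w$. It is therefore a combination of $\log\vr$
and integer powers of $\vr$. Since $|w|\les\vr^\delta$ for all $\vr>0$, it vanishes.

Finally, integrate the identity
$$\pr_u(\sqrt\vr\,\pr_vw_i)=\sqrt\vr\,\cL w_i-\frac{\pr_uw_i}{4\sqrt\vr}
+\frac{K^2w_i}{4\vr^{3/2}}$$
along $v=0$ from $u=-S$ to $u=-2$, and integrate the middle term by parts. This gives
$\limsup_i|\pr_vw_i(-2,0)|\les S^{\delta-1/2}$, a contradiction for large $S$.
\end{proof}

\subsection{Reduction to the flat wave operator}

Given a triangle $\Delta\subset\Q^+$, reparametrize $u$ and $v$ by the same function so
that $\Om=1$ on the axis. Then $r_v=-r_u=\frac12$ there. We call these coordinates
\emph{normalized}. By Lemma \ref{lem:apriori} the change of coordinates is uniformly
bi-Lipschitz. Choose $\theta$ so that $A=a\,dv$, with $a=0$ on the lower side of $\Delta$,
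and put $\psi=\Phi|_{\theta=0}$. Then
$$a_u=\Om^2Jr^{-3},\qquad q=\psi_u,\qquad p=\psi_v-aX .$$

\begin{lemma}\label{lem:reduce}
Suppose that $\vr(|p|+\beta)\le\sigma\vr^\delta\le\sigma_0$ on $\Delta$, where $\sigma$ is
a constant and $\sigma_0$ is sufficiently small. Then
\begin{equation}\label{small}
\sqrt r\,\cB+\sqrt\mm+\vr|a|+\vr^2|a_u|+|2r_v-1|+|2r_u+1|+\Big|\frac r\vr-1\Big|+|\Om-1|
\les\sigma\vr^\delta .
\end{equation}
The image of $\psi$ lies in the normal chart centred at its value at the lower vertex. In
this chart $\|\psi\|_\Delta\les\sigma$, and
\begin{equation}\label{Lpsi}
\cL\psi=c_1\psi_u+c_2\psi_v+c_3\frac{K\psi}\vr-\frac{\Om^2}4\nabla V,\qquad
|c_i|\les\sigma\vr^{\delta-1}.
\end{equation}
The constants do not depend on the size of $\Delta$.
\end{lemma}

\begin{proof}
Integrate from the axis along outgoing rays. We obtain in turn
$|X|\les\sigma\vr^\delta$, then $|J|\les\sigma^2\vr^{1+2\delta}$ from \eqref{ruv}, and then
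$\mm\les\sigma^2\vr^{2\delta}$ from \eqref{flux}. The bounds on $r$ and $\Om$ follow from
\eqref{logr} and $|n^2-1|\les\mm$. Next $|a_u|\les\sigma\vr^{\delta-2}$, and integration
from the lower side bounds $a$. This proves \eqref{small}.

Consequently $|\psi_v|\les\sigma\vr^{\delta-1}$, and by \eqref{flux},
$\int_u^v\vr|\psi_u|^2du'\les\mm(u,v)\les\sigma^2\vr^{2\delta}$. As in \eqref{hold}, the
image has diameter $O(\sigma_0)$. Let $\Gamma_N$ be the bilinear form given by the
Christoffel symbols of the chart at $\psi$. Then
$$D_up=\psi_{uv}-a_uK\psi-aK\psi_u+\Gamma_N(\psi_u,p),\qquad
\nabla_XX=K^2\psi+\Gamma_N(K\psi,K\psi).$$
So \eqref{wave} takes the form \eqref{Lpsi}, with
\begin{equation}\label{ci}
\begin{gathered}
c_1=\frac1{4\vr}-\frac{r_v}{2r}+aK-\Gamma_N(\cdot,p),\qquad
c_2=-\frac1{4\vr}-\frac{r_u}{2r},\\
\frac{c_3}\vr=\Big(\frac{\Om^2}{4r^2}-\frac1{4\vr^2}\Big)K+\frac{ar_u}{2r}+\frac{a_u}2
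+\frac{\Om^2}{4r^2}\Gamma_N(K\psi,\cdot).
\end{gathered}
\end{equation}
The bounds on the $c_i$ follow from \eqref{small}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:holder}}

We use normalized coordinates. By Lemma \ref{lem:reduce}, applied to the upper part of the
triangle, it suffices to show that
$$\mathcal M=\max_{\Delta(u_0,v_0)}(v-u_0)^\delta\vr^{1-\delta}(|p|+\beta)\les\ep .$$
Suppose that $\mathcal M>0$, and let it be attained at $x$. Let $R>2$ be a constant to be
fixed. If $v(x)-u_0\le2R\vr(x)$, then $\mathcal M\les R^\delta\ep$. If $|p(x)|\le\beta$,
then $\mathcal M\les\beta(v_0-u_0)\les\ep$. We rule out the remaining case.

Rescale and translate so that $x=(-2,0)$, and put $\sigma=4|p(x)|\les\ep$. The triangle
$\Delta'=\Delta(-R,0)$ lies in the original one, and $v-u_0$ varies on it by a factor of
at most two. By maximality, $\vr(|p|+\beta)\le\sigma\vr^\delta$ on $\Delta'$. If $\ep_0$
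is small in terms of $R$, Lemma \ref{lem:reduce} applies on $\Delta'$ and gives
$$\|\psi\|_{\Delta'}\le C_1\sigma,\qquad
\sup_v\int_{-R}^v\vr|\cL\psi|\,du\les R^{2\delta}\sigma^2,\qquad
|p-\psi_v|(x)\les\sigma^2,$$
with $C_1$ independent of $R$. Take $R$ from Lemma \ref{lem:linear} with
$\alpha=1/(8C_1)$, and then take $\ep_0$ small. That lemma, applied to
$\psi/(C_1\sigma)$, gives $|\psi_v(x)|\le\sigma/8$. This contradicts
$|p(x)|=\sigma/4$.\qed

\section{An improved bound for $d\Phi$}\label{sec:dphi}

For the rest of the paper, $O=(0,0)$ is a first singularity with $m_*=0$. As in
\cite{CTZ}, we improve the exponent $\delta$ by differentiating the equation in time.

\begin{proposition}\label{prop:improved}
Near $O$, in the region $v\le0$, we have $\cA+\cB\le Cr^{3/10}$.
\end{proposition}

\begin{proof}
By \eqref{key}, $r\cB^2\to0$ at $O$ within $v\le0$. Let $\ep>0$ be small. We apply
Proposition \ref{prop:holder} close to $O$, normalize the coordinates, and rescale. We may
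then assume that $\vr(|p|+\beta)\le\ep\vr^\delta$ for $-1\le u\le v<0$. So Lemma
\ref{lem:reduce} holds with $\sigma=\ep$ on $\Delta=\Delta(-1,v_0)$, for each
$v_0\in(-\frac12,0)$, in a fixed gauge and chart.

A dot now denotes $\pr_\tau=\pr_u+\pr_v$. Let $\cN_1$ and $\cN_2$ be the two terms of
$\|\dot\psi\|_\Delta$, in the order in which they appear. Put
$$\Theta=\sup_\Delta\vr^{-\delta}\Big(|\dot r_u|+|\dot r_v|+|\dot\Om|
+\frac{|\dot J|}\vr\Big),\qquad
\cN=C_0+\Theta+\sup_\Delta|\dot\psi|+\cN_1+\cN_2 .$$
These are finite by smoothness and the normalization on the axis. The constant $C_0$
bounds finitely many norms of the solution on compact sets not containing $O$. It is
chosen last, and does not depend on $v_0$. Implicit constants in Steps 1--3 do not depend
on $\ep$, $C_0$ or $v_0$.

\emph{Step 1: the metric.} We have $|\dot r|\les\cN\vr^{1+\delta}$,
$|K\dot\psi|\les\cN_1\vr^\delta$ and $|\dot a_u|\les\cN\vr^{\delta-2}$. On $u=-1$,
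$|\dot a|=|a_u|\le C_0$. Hence $|\dot a|\les\cN\vr^{\delta-1}$, and
$|\dot p|\les\cN\vr^{\delta-1}$ in the chart. Differentiating \eqref{ray} and \eqref{ruv},
and using \eqref{small}, we get
$$\vr^{-1}|\dot J_v|+|\dot r_{uv}|+|\pr_v\pr_\tau(\Om^{-2}r_v)|\les\ep\cN\vr^{2\delta-1}.$$
The functions $\dot J,\dot r_u,\dot r_v,\dot\Om$ vanish on the axis. Integrating from
there gives $\Theta\les\ep\cN$.

\emph{Step 2: the flux.} By \eqref{ci} and Step 1, $|\dot c_i|\les\cN\vr^{\delta-1}$.
Since $\pr_\tau$ commutes with $\cL$, equation \eqref{Lpsi} gives
$$|\cL\dot\psi|\les\vr^{\delta-1}\big(\ep|\dot\psi_u|+\cN|\psi_u|
+\ep\cN\vr^{\delta-1}\big).$$
We sum over dyadic intervals of $\vr$, using $3\delta>1$, and obtain
\begin{equation}\label{source}
\int_u^v\vr|\cL\dot\psi|\,du'\les\ep\cN\vr^{2\delta},\qquad
\int_u^v\vr|\cL\dot\psi|\,|\dot\psi_u+\dot\psi_v|\,du'\les\ep\cN^2\vr^{3\delta-1}.
\end{equation}
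Integrate the energy identity
$$\pr_v\Big(\vr|w_u|^2+\frac{|Kw|^2}{4\vr}\Big)
+\pr_u\Big(\vr|w_v|^2+\frac{|Kw|^2}{4\vr}\Big)=2\vr\,\cL w\cdot(w_u+w_v)$$
for $w=\dot\psi$ over $\Delta(u,v)$. This yields $\cN_2^2\les\cN_1^2+\ep\cN^2$. By
\eqref{hold}, $\sup|\dot\psi|\les C_0+\cN_1+\cN_2$. Together with Step 1 we obtain, for
small $\ep$,
\begin{equation}\label{N}
\cN\le C_2(C_0+\cN_1).
\end{equation}

\emph{Step 3: the outgoing derivative.} Take $R$ from Lemma \ref{lem:linear} with
$\alpha=1/(2C_2)$, and let $\cN_1$ be attained at $x$. If $v(x)+1>R\vr(x)$, we rescale $x$
to $(-2,0)$ and apply the lemma to $\dot\psi/(\cN\vr(x)^\delta)$. By \eqref{source}, its
source term is $O(\ep R^\delta)$. So $\cN_1\le\cN/(2C_2)$ for small $\ep$. If
$v(x)\le-\frac12$, then $\cN_1\le C_0$.

In the remaining case $\vr(x)\ge1/(2R)$, so $x$ lies in a compact set on which the
solution is smooth in the original coordinates. The normalized coordinate $v$ is only
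known to be bi-Lipschitz up to $v=0$, so we write
$$\dot\psi_v=\psi_{uv}+\big(\psi_{vv}-2(\log\Om)_v\psi_v\big)-2(\log\Om)_u\psi_v
+2\Om^{-1}\dot\Om\,\psi_v .$$
The first two terms are components of the $\check\g$-Hessian of $\psi$, and $(\log\Om)_u$
does not change under reparametrization of $v$. Hence $\cN_1\le C_0+C\ep\Theta$.

In all three cases, \eqref{N} gives $\cN\les C_0$ for small $\ep$. Letting
$v_0\uparrow0$, we conclude that $\dot\psi$ is bounded.

\emph{Step 4: conclusion.} Constants may now depend on $C_0$. Since
$\psi_u=\dot\psi-\psi_v=O(\vr^{\delta-1})$, \eqref{Lpsi} gives
$\cL\psi=O(\vr^{2\delta-2})$. Fix $v\in[-\frac12,0)$, and let a prime denote
$d/d\log\vr=-2\vr\pr_u$. For $y=2\vr\psi_v$ and $z=K\psi$ we find
$$y'=-Kz+\vr\dot\psi-4\vr^2\cL\psi,\qquad z'=Ky-2\vr K\dot\psi .$$
The constant matrix of this system is symmetric with integer eigenvalues, and the forcing
is $O(\vr^{2\delta})$. Integrate the components with eigenvalue at most $0$ from the axis,
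where $(y,z)\to0$. Integrate the others from $u=-1$, where $\vr\ge\frac14$. Since
$0<2\delta<1$, we get $|y|+|z|\les\vr^{2\delta}$. With \eqref{small} and
$|J|\les\vr^{1+2\delta}$, this gives $\cA+\cB\les r^{2\delta-1/2}=r^{3/10}$. The bound
extends to $v=0$ by continuity.
\end{proof}

\section{Regularity in the absence of concentration}\label{sec:ext}

We now prove Theorem \ref{thm:small} by continuing the solution past $O$. We return to the
original smooth null coordinates. Constants may depend on the solution.

\subsection{Bounds outside the cone}

Let $\la\ge1$ be a constant, fixed below in terms of the constants of Lemma
\ref{lem:apriori}. For small $v_1>0$ and $t_0<0$, put
$$S_t=\{\la u+v=t,\ v\le v_1\},\qquad \mathcal U=\bigcup_{t_0\le t<0}S_t .$$
By Lemma \ref{lem:first}, $\mathcal U\subset\Q^+$. We use the same symbols for the lifts
of these sets to $M$.

We claim that $\cA$ and $\cB$ are bounded on $\mathcal U$. For $v\le0$ this follows from
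Proposition \ref{prop:improved}. Fix a small $u_0<0$ and let $u_0<u_1<0$. Let $H(\la')$ be
the maximum of $\cB$ on the compact set $u_0\le u\le u_1$,
$0\le v\le\min(v_1,\la'|u|)$. There $r\gtrsim|u|$, so \eqref{AB} gives
$$\cA(u,v)\les|u|^{3/10}+\frac v{|u|}H\Big(\frac v{|u|}\Big),\qquad
\cB(u,v)\les1+\int_{u_0}^u\frac{\cA(u',v)}{|u'|}\,du'\les1+\int_0^{v/|u|}H .$$
By Gronwall's lemma, $H(\la)$ is bounded independently of $u_1$. This proves the claim.

\subsection{Higher derivatives}

The vector field dual to $\frac12{*d\xi^\flat}$ is smooth on $M$. Up to signs, its
horizontal part is $nT$ and its vertical part is $Jr^{-2}\xi$. On $\mathcal U$ we have
$|J|/r\les\sqrt r$, so after shrinking $\mathcal U$ we may assume that $|J|/r\le n/2$. Let
$\hat T$ be the future unit multiple of this field. We measure tensors with the
Riemannian metric $\g+2\hat T^\flat\otimes\hat T^\flat$, which is comparable to
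$du^2+dv^2+r^2(d\theta+A)^2$.

In three dimensions the curvature tensor is determined by the Ricci tensor, so
$|\mathrm{Riem}|\les1+|d\Phi|^2\les1/r$. The Killing identity for $\xi$ then gives
$|\nabla\hat T|\les1$. Since $|d\Phi|\les r^{-1/2}$ is integrable along null rays,
$\Phi(\mathcal U)$ is relatively compact.

Put $\Phi_j=\nabla^{j-1}d\Phi$, and commute \eqref{EWM} with covariant derivatives. This
bounds $|\Box_\g\Phi_j|$ by a sum of products $|\Phi_{j_1}|\cdots|\Phi_{j_k}|$. In each
product either $k\ge3$ and $\sum j_i=j+2$, or $\sum j_i\le j$. Let
$$E_j(t)=\|\Phi_j\|_{L^2(S_t)}+\|\Phi_{j+1}\|_{L^2(S_t)}.$$
The surfaces $S_t$ are uniformly spacelike, and the flux through $v=v_1$ has the
favourable sign. The energy estimate with multiplier $\hat T$ therefore reads
\begin{equation}\label{energy}
E_j(t)\les E_j(t_0)+\int_{t_0}^t\Big(E_j(t')+\big\||\Box_\g\Phi_j|
+|\Phi_1|^2|\Phi_j|\big\|_{L^2(S_{t'})}\Big)dt' .
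\end{equation}
The radii of the discs $S_t$ are bounded below, and their area element is comparable to
$r\,dr\,d\theta$. The function $|\Phi_j|$ is rotationally invariant, with
$|d|\Phi_j||\les|\Phi_j|+|\Phi_{j+1}|$. So the Sobolev inequality gives
$\|\Phi_j\|_{L^k(S_t)}\les E_j(t)$ for every $k<\infty$, uniformly in $t$.

On $S_t$ we have $|\Phi_1|\les r^{-1/5}$ where $v\le0$. Where $v\ge0$, we have
$|\Phi_1|\les r^{-1/2}$ and $r\gtrsim|t|$. Hence
$\||\Phi_1|^3\|_{L^2(S_t)}\les|t|^{-1/2}$. This is integrable, so $E_1$ is bounded. Suppose
that $j\ge2$ and that $E_1,\dots,E_{j-1}$ are bounded. Each product above contains at most
one factor $\Phi_j$, and its other factors are bounded in every $L^k$, $k<\infty$. So the
integrand in \eqref{energy} is $O(1+E_j)$, and $E_j$ is bounded. By induction and Sobolev
embedding, all $\Phi_j$ are bounded on $\mathcal U$. So are all covariant derivatives of
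the curvature tensor.

\subsection{Proof of Theorem \ref{thm:small}}

Let $x\in\Gamma$ be close to $O$, and consider the unit speed geodesics from $x$
orthogonal to $\Gamma$. They are horizontal. Since $\nabla\hat T$ is bounded, their
tangents have Riemannian length at most $2$ for a uniform distance, as long as they remain
in $\mathcal U$. Along them $-\Om^2\,du/ds\;dv/ds=1$, so $dv/ds\sim-du/ds\sim1$, with
constants that depend only on Lemma \ref{lem:apriori}. We fix $\la$ so large that
$\la u+v$ decreases along them. They then stay in $\mathcal U$ for a length $\sigma>0$
independent of $x$, and sweep out an embedded acausal spacelike disc.

By the Jacobi equation and the bounds just proved, the Cauchy data induced on this disc
are bounded in every $C^k$ in normal coordinates, uniformly in $x$. For small $\sigma$ the
induced metric is close to the Euclidean one. The local existence theorem gives a
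development of these data that contains the axis for a proper time independent of $x$.
The closed disc is contained in a Cauchy surface of $M$ \cite{BS}, so this development
embeds in $M$ by maximality \cite{CBG}. For $x$ close to $O$, this continues $\Gamma$
beyond $O$, a contradiction. Hence $m_*>0$, and the proof is complete.\qed

\end{document}
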